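# From Steiner Formulas to the Sausage Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1975, L. Fejes Tóth conjectured that, in every dimension $d\ge5$, the convex hull of $n$ non-overlapping unit balls has the least volume when the balls touch in a row. Betke and Henk established the conjecture for $d\ge42$. This paper proves it for all $d\ge5$ and shows that the row is the only minimizer. The main tool is a Steiner formula with a weight function chosen so that its integral takes the same value on every convex cone. This weight yields an upper bound for the number of balls in terms of the intrinsic volumes of the convex hull of their centers.

## 1. Introduction

In 1975, L. Fejes Tóth [FT75] asked how to arrange $n$ unit balls in $\mathbb R^d$, without overlap, so that their convex hull is as small as possible. One candidate is the *sausage*, in which the centers lie on a line and consecutive balls touch. He conjectured that the sausage is optimal whenever $d\ge5$. If $P$ is the convex hull of the centers, the claim reads

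$$\operatorname{Vol}(P+\mathsf B_d)\ \ge\ \kappa_d+2(n-1)\,\kappa_{d-1}. \tag{1.1}$$

Here $\mathsf B_j$ is the unit ball of $\mathbb R^j$, and $\kappa_j$ is its volume. The restriction on $d$ is necessary. In dimensions two, three, and four, the best lattice packings are denser than an infinite sausage, so (1.1) fails for large $n$.

Early work treated packings whose centers span few dimensions. Betke, Gritzmann, and Wills [BGW82] proved (1.1) when $\dim P\le\frac7{12}(d-1)$, and Betke and Gritzmann [BG84] proved it when $\dim P\le\min\{9,d-1\}$. Betke, Henk, and Wills [BHW94] obtained the full conjecture for $d\ge13387$. Betke and Henk [BH98] lowered the threshold to $d\ge42$, which is the strongest published result that we know. See [Bör04, HW21] for surveys.

Theorem 4.1 establishes (1.1) for every $d\ge5$, with equality only for the sausage.

The method comes from the master Steiner formula of McCoy and Tropp [MT14, Thm. 3.1]. They integrate an arbitrary function of two quantities: the length of the projection of a point onto a convex cone, and the distance from the point to the cone. The result is an average of the values obtained on subspaces, weighted by the conic intrinsic volumes. One may therefore design the function to suit a geometric question and then estimate the integral by analysis.

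For packings, the right choice is

$$\int_{\mathbb R^d}\mathbf 1\{\|\Pi_K(x)\|<1\}\,\bigl(1+\operatorname{dist}^2(x,K)\bigr)^{-(d+2)/2}\,dx. \tag{1.2}$$

This integral equals $\kappa_d$ for every subspace $K$. By the formula of McCoy and Tropp, it equals $\kappa_d$ for every closed convex cone. We show that it is *at least* $\kappa_d$ for every closed convex set that contains the origin. If we move the origin to each center of a packing in turn, the indicators have disjoint supports, and the Euclidean Steiner formula evaluates the total.

The resulting inequality settles the conjecture for thin packings. For round packings, we combine a version for larger balls with Rogers's bound for Voronoi cells [Rog58]. The Alexandrov–Fenchel inequality shows that these cases cover all packings.

### 1.1. Roadmap

Section 2 reviews intrinsic volumes. Section 3 states upper and lower bounds for the volume of an expanded packing, and Section 4 deduces the sausage conjecture from them. Section 5 contains the material on Voronoi cells that supports the lower bound. Section 6 proves the upper bound.

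### 1.2. Notation and basic concepts

A *packing* is a finite nonempty set $X\subset\mathbb R^d$ whose points, the *centers*, are at mutual distance at least two. Throughout, $n=|X|$ and $P=\operatorname{conv}X$. We set $\kappa_0=1$.

For a closed convex set $K$, let $\Pi_K(x)$ be the point of $K$ nearest to $x$. Each $c\in K$ satisfies $\langle x-\Pi_K(x),\,c-\Pi_K(x)\rangle\le0$, so

$$\|x-c\|^2\ \ge\ \|\Pi_K(x)-c\|^2+\operatorname{dist}^2(x,K). \tag{1.3}$$

Equality holds when $K$ is a cone with apex $c$.

## 2. The intrinsic volumes of a polytope

For a face $F$ of $P$, let $N_F$ be the normal cone, and let $\angle(N_F)$ be the fraction of its linear hull that it occupies. The $i$th *intrinsic volume* is

$$V_i(P):=\sum_{\dim F=i}\operatorname{Vol}_i(F)\,\angle(N_F).$$

The orthogonal sums $\operatorname{relint}(F)+N_F$ partition $\mathbb R^d$. Integrating over each piece gives a classical formula; compare [Had75, LMNPT20].

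**Fact 2.1 (Weighted Steiner formula).** *For each Borel function $h\ge0$,*

$$\int_{\mathbb R^d}h(\operatorname{dist}(x,P))\,dx=\sum_{i=0}^dV_i(P)\int_{\mathbb R^{d-i}}h(\|y\|)\,dy.$$

*The integral over $\mathbb R^0$ means $h(0)$.*

Define normalized intrinsic volumes $w_i$ by $\kappa_{d-i}V_i(P)=\kappa_d\binom di w_i$. Then $w_0=1$, and $w_i>0$ exactly when $i\le\dim P$. Fact 2.1 gives

$$\operatorname{Vol}(P+\mathsf B_d)=\kappa_d\sum_{i=0}^d\binom diw_i. \tag{2.1}$$

**Fact 2.2 (Alexandrov–Fenchel [Sch14, Thm. 7.3.1]).** *For $1\le i\le d-1$, we have $w_i^2\ge w_{i-1}w_{i+1}$.*

When $\dim P=d$, we measure the roundness of $P$ by the ratio $\varrho:=w_{d-1}/w_{d-2}$. Since $\log w_i$ is concave in $i$,

$$w_i\le\varrho^{\,i-d+2}\,w_{d-2}\quad\text{for }0\le i\le d,\quad\text{with equality for }i=d-2,\ d-1. \tag{2.2}$$

Two families of constants appear repeatedly:

$$A_m:=\frac{2\kappa_{m-1}}{\kappa_m}\qquad\text{and}\qquad\alpha_i:=\frac{2\kappa_{d-1}}{\kappa_i\,\kappa_{d-i}}.$$

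The sequence $A_m$ is strictly increasing because $1/A_m=\int_0^1(1-z^2)^{(m-1)/2}\,dz$. It satisfies $A_mA_{m+1}=2(m+1)/\pi$, and hence $A_{m+2}=\frac{m+2}{m+1}A_m$. In particular,

$$A_2=\frac4\pi,\quad A_4=\frac{16}{3\pi},\quad A_5=\frac{15}8,\quad A_6=\frac{32}{5\pi},\quad A_7=\frac{35}{16}.$$

Induction in steps of two yields

$$A_d\le(d+3)/4\quad\text{for }d\ge5. \tag{2.3}$$

Next, $\alpha_i=\alpha_{d-i}$ and $\alpha_{i+1}/\alpha_i=A_{i+1}/A_{d-i}$. Thus $\alpha_i$ is strictly decreasing for $0\le i\le d/2$, and

$$\alpha_0=A_d,\qquad\alpha_1=1,\qquad\alpha_2=\frac{A_2}{A_{d-1}},\qquad\alpha_3=\frac3{d-1}. \tag{2.4}$$

For $d=5,6,7$, the values of $\alpha_2$ are $3/4$, $32/(15\pi)<0.68$, and $5/8$. They continue to decrease with $d$.

## 3. A Steiner inequality for packings

We study the union $X+R\,\mathsf B_d$ obtained by expanding each ball of the packing to radius $R\ge1$. An upper bound for its volume involves the intrinsic volumes of $P$, while a lower bound involves the number $n$.

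### 3.1. The master inequality

Let $z_i$ be uniformly distributed in $\mathsf B_i$, and define

$$\mu_i(R):=\mathbb E\,\bigl(R^2-\|z_i\|^2\bigr)^{(d-i)/2}\quad\text{for }0\le i\le d.$$

By Fubini's theorem,

$$\kappa_i\,\kappa_{d-i}\,\mu_i(R)=\operatorname{Vol}\bigl(R\,\mathsf B_d\cap(\mathsf B_i\times\mathbb R^{d-i})\bigr)\le\kappa_dR^d, \tag{3.1}$$

with equality when $R=1$.

**Theorem 3.1 (Master inequality for packings).** *For each packing $X\subset\mathbb R^d$ and each $R\ge1$,*

$$\operatorname{Vol}(X+R\,\mathsf B_d)\ \le\ \sum_{i=0}^d\kappa_{d-i}\,\mu_i(R)\,V_i(P).$$

The proof appears in Section 6. At $R=1$, the left-hand side equals $n\kappa_d$, and we obtain a bound that does not depend on the ambient dimension.

**Corollary 3.2 (Counting by intrinsic volumes).** *Every packing satisfies*

$$n\ \le\ \sum_{i=0}^d\frac{V_i(P)}{\kappa_i}.$$

The first two terms are $1+\frac12V_1(P)$, so the sausage gives equality. In the plane, Groemer [Gro60] proved a sharper inequality with $1/\sqrt{12}$ in place of $1/\kappa_2$. Higher-dimensional bounds of this form have been proposed as a route to the sausage conjecture; see [GW93].

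### 3.2. How small can the expansion of a packing be?

Let $s_1=1$, and let $(s_2,\dots,s_d)$ be uniformly distributed on the set $1\ge s_2\ge\dots\ge s_d\ge0$. For $1\le k\le d$, define

$$R_k:=\sqrt{\frac{2k}{k+1}}\qquad\text{and}\qquad\sigma_{d,k}:=\mathbb E\Bigl(\sum_{j=1}^k\frac{2s_j^2}{j(j+1)}\Bigr)^{-d/2}.$$

Thus $\sigma_{d,1}=1$, while $\sigma_{d,d}$ is Rogers's bound for the packing density.

**Proposition 3.3 (Truncated Rogers bound).** *Every packing satisfies $\operatorname{Vol}(X+R_k\mathsf B_d)\ge n\kappa_d/\sigma_{d,k}$.*

This result is Rogers's argument [Rog58] applied to a Voronoi cell cut off by a ball. Bezdek and Lángi [BL15] give closely related bounds. We need the following estimates for the constants.

**Lemma 3.4 (Values of the constants).** *For $d\ge3$, we have $\sigma_{d,3}\le\frac{27}{16}(2/3)^{d/2}$. Moreover,*

$$\sigma_{6,3}<0.471,\qquad\sigma_{5,2}<0.618,\qquad\sigma_{5,4}<0.53.$$

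Section 5 proves both statements.

## 4. The sausage conjecture

**Theorem 4.1 (Sausages are optimal).** *Let $d\ge5$. Every packing of $n$ points in $\mathbb R^d$ satisfies*

$$\operatorname{Vol}(P+\mathsf B_d)\ \ge\ \kappa_d+2(n-1)\,\kappa_{d-1}.$$

*Equality holds if and only if the centers are collinear and consecutive centers are at distance two.*

The proof occupies this section. We first convert the results of Section 3 into linear inequalities for the $w_i$. We then choose among these inequalities according to the roundness $\varrho$.

### 4.1. Linear bounds for the deficit

Let $\Delta$ be the difference between the two sides of (1.1), divided by $\kappa_d$. By (2.1),

$$\Delta=A_d\,(1-n)+\sum_{i=1}^d\binom diw_i.$$

**Proposition 4.2 (Deficit bounds).** *Fix $1\le k\le d$. Put $\mu_i=\mu_i(R_k)$, $\theta=A_d\,\sigma_{d,k}$, and $\Gamma=R_k^d\,\sigma_{d,k}$. Then*

$$\Delta\ge\sum_{i=0}^de_iw_i,\quad\text{where}\quad e_0=A_d-\theta\mu_0\quad\text{and}\quad e_i=\binom di(1-\theta\mu_i)\ \text{ for }i\ge1.$$

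*Furthermore, $\theta\mu_i\le\Gamma\alpha_i$ for each $i$. When $k=1$, we have $\theta\mu_i=\alpha_i$.*

*Proof.* Theorem 3.1 and Proposition 3.3 give $A_d\,n\le\theta\sum_{i=0}^d\binom di\mu_iw_i$. Substitute this bound into the formula for $\Delta$. The last two claims restate (3.1). ∎

### 4.2. Flat packings and thin packings

Take $k=1$. In view of (2.4) and the symmetry of the $\alpha_i$, the coefficients $e_0$, $e_1$, and $e_{d-1}$ vanish. Hence

$$\Delta\ \ge\ \sum_{i=2}^{d-2}\binom di(1-\alpha_i)\,w_i-(A_d-1)\,w_d. \tag{4.1}$$

Each factor $1-\alpha_i$ in the sum is positive.

Suppose that $\dim P<d$. Then $w_d=0$, so $\Delta\ge0$. This conclusion holds in every dimension $d\ge2$. For $d\ge5$, equality forces $w_2=0$, which means that the centers are collinear. For collinear centers, $\Delta=0$ exactly when $P$ has length $2(n-1)$.

It remains to prove that $\Delta>0$ when $\dim P=d\ge5$. Suppose first that $\varrho\le3/2$. Then (2.2) gives $w_d\le\frac94w_{d-2}$. Keep only the term $i=d-2$ of the sum in (4.1), and use $\alpha_{d-2}\le3/4$ and (2.3):

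$$\Delta\ \ge\ \frac{d-1}4\Bigl(\frac d2-\frac94\Bigr)w_{d-2}\ >\ 0.$$

### 4.3. Round packings in dimension six and higher

Assume that $d\ge6$ and $\varrho\ge3/2$. Take $k=3$, so that $R_k^2=3/2$. We claim that

$$\theta\le1,\qquad\Gamma\le1.7,\qquad\Gamma\alpha_2\le1.1,\qquad\Gamma\alpha_3\le1. \tag{4.2}$$

For $d=6$, Lemma 3.4 gives $\theta<2.04\cdot0.471<1$ and $\Gamma<1.6$, while $\alpha_2<0.68$ and $\alpha_3=0.6$.

For $d\ge7$, the lemma gives $\Gamma\le27/16$, while $\alpha_2\le5/8$ and $\alpha_3\le1/2$. In addition, $\theta\le\frac{27}{16}A_d(2/3)^{d/2}$. This bound is less than $0.9$ at $d=7$. It decreases thereafter because $A_{d+1}/A_d\le A_{d+2}/A_d\le9/8<\sqrt{3/2}$. Thus (4.2) holds.

Next, we estimate the coefficients in Proposition 4.2. Write $N=\binom d2$, and note that $d\le0.4N$ and $A_d\le0.15N$. Recall that $\mathbb E\|z_i\|^2=i/(i+2)$.

- We have $\mu_d=1$, and Jensen's inequality gives $\mu_{d-1}^2\le\frac32-\frac{d-1}{d+1}\le1$. Therefore $e_d\ge0$ and $e_{d-1}\ge0$.
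- We have $\mu_{d-2}=\frac12+\frac2d\le\frac56$. Therefore $e_{d-2}\ge N/6$.
- For $3\le i\le d-3$, we have $\theta\mu_i\le\Gamma\alpha_3\le1$. Therefore $e_i\ge0$.
- The bound $\theta\mu_i\le\Gamma\alpha_i$ gives $e_2\ge-0.1N$, $e_1\ge-0.7d\ge-0.28N$, and $e_0\ge-0.7A_d\ge-0.105N$.

Since $d\ge6$ and $\varrho\ge3/2$, inequality (2.2) implies that $w_i\le(2/3)^{4-i}w_{d-2}$ for $i=0,1,2$. Consequently,

$$\frac{\Delta}{N\,w_{d-2}}\ \ge\ \frac16-0.1\cdot\frac49-0.28\cdot\frac8{27}-0.105\cdot\frac{16}{81}\ >\ 0.018.$$

### 4.4. Round packings in dimension five

Dimension five leaves little room, so we use two radii. Write $a=R_k^2$. Direct integration gives

$$\mu_0=a^{5/2},\qquad\mu_1=a^2-\tfrac23a+\tfrac15,\qquad\mu_2=\tfrac25\bigl(a^{5/2}-(a-1)^{5/2}\bigr),$$

$$\mu_3=a-\tfrac35,\qquad\mu_4=\tfrac43\bigl(\mu_2-(a-1)^{3/2}\bigr),\qquad\mu_5=1.$$

Since $A_5=15/8$, Lemma 3.4 shows that $\theta<1.16$ for $k=2$ and that $\theta<1$ for $k=4$. Table 4.1 records the resulting estimates.

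**Table 4.1: Coefficients in dimension five.** The radii are $a=4/3$ for $k=2$ and $a=8/5$ for $k=4$.

| | $i=0$ | $i=1$ | $i=2$ | $i=3$ | $i=4$ | $i=5$ |
|---|---|---|---|---|---|---|
| $k=2$: $\mu_i\le$ | 2.053 | 1.089 | 0.796 | 0.734 | 0.805 | 1 |
| $k=2$: $e_i\ge$ | −0.51 | −1.32 | 0 | 1.48 | 0.33 | −0.16 |
| $k=4$: $\mu_i\le$ | 3.239 | 1.694 | 1.184 | 1 | 0.959 | 1 |
| $k=4$: $e_i\ge$ | −1.37 | −3.47 | −1.84 | 0 | 0.2 | 0 |

The lower bounds for $e_i$ are positive only at $i=3,4$, where (2.2) is an equality. We may therefore replace each $w_i$ by $\varrho^{\,i-3}w_3$. For $k=2$, this step gives

$$\Delta/w_3\ \ge\ -0.16\,\varrho^2+0.33\,\varrho+1.48-1.32\,\varrho^{-2}-0.51\,\varrho^{-3}.$$

The right-hand side is concave in $\varrho$. It exceeds $0.8$ at $\varrho=3/2$ and exceeds $0.14$ at $\varrho=4$. Hence $\Delta>0$ for $3/2\le\varrho\le4$.

For $k=4$, we obtain

$$\Delta/w_3\ \ge\ 0.2\,\varrho-1.84\,\varrho^{-1}-3.47\,\varrho^{-2}-1.37\,\varrho^{-3}.$$

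The right-hand side is increasing, and it exceeds $0.1$ at $\varrho=4$. Hence $\Delta>0$ for $\varrho\ge4$.

### 4.5. Summary of the cases

Section 4.2 treats $\dim P<d$, including the case of equality, and it treats full-dimensional packings with $\varrho\le3/2$. Sections 4.3 and 4.4 treat $\varrho\ge3/2$ for $d\ge6$ and $d=5$, respectively. This completes the proof of Theorem 4.1. ∎

## 5. Background on Voronoi cells

This section establishes Proposition 3.3 and Lemma 3.4.

### 5.1. The dissection of a truncated cell

*Proof of Proposition 3.3.* Translate so that $0\in X$, and let $D$ be the Voronoi cell of the origin. The cells have disjoint interiors, so it suffices to show that $\operatorname{Vol}(D\cap R_k\mathsf B_d)\ge\kappa_d/\sigma_{d,k}$. By approximation, we may replace $R_k\mathsf B_d$ with an arbitrary polytope $Q$ that contains it. Note that $D\cap Q\supset\mathsf B_d$.

Set $\ell_j=\min\{2j/(j+1),\,R_k^2\}$ for $0\le j\le d$. We claim that each point $x$ in a face $F$ of $D\cap Q$ of codimension $j\ge1$ satisfies $\|x\|^2\ge\ell_j$.

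If $F\subset\partial Q$, then $\|x\|\ge R_k$. Otherwise, $F$ lies in at least $j$ bisecting hyperplanes, so there are distinct centers $c_0=0,c_1,\dots,c_j$ at distance $\|x\|$ from $x$. Blichfeldt's inequality [Bli29] gives

$$2j(j+1)\le\sum_{p<q}\|c_p-c_q\|^2\le(j+1)\sum_{p}\|c_p-x\|^2=(j+1)^2\|x\|^2.$$

The claim follows.

For each chain of faces $F_1\supset\dots\supset F_d$ with $\operatorname{codim}F_j=j$, let $v_j$ be the point of $F_j$ nearest to the origin. Form the simplex $T=\operatorname{conv}\{0,v_1,\dots,v_d\}$. The nondegenerate simplices of this kind dissect $D\cap Q$. Indeed, each face is dissected by the pyramids that join its chosen point to those of its facets that miss the point, and we can induct on the dimension.

For $i\le j$, the point $v_j$ belongs to $F_i$, so $\langle v_i,v_j\rangle\ge\|v_i\|^2\ge\ell_i$. Let $\lambda$ be uniform on the probability simplex in $\mathbb R^d$, and put $\xi=\sum_j\lambda_jv_j$. The tail sums $s_j=\lambda_j+\dots+\lambda_d$ have the distribution specified in Section 3.2, and

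$$\|\xi\|^2\ \ge\ \sum_{i,j}\lambda_i\lambda_j\,\ell_{\min\{i,j\}}=\sum_{j=1}^d(\ell_j-\ell_{j-1})\,s_j^2=\sum_{j=1}^k\frac{2s_j^2}{j(j+1)}\ \ge\ 1.$$

A uniform point of $T$ has the form $u^{1/d}\xi$, where $u$ is uniform on $[0,1]$ and independent of $\xi$. Therefore

$$\frac{\operatorname{Vol}(T\cap\mathsf B_d)}{\operatorname{Vol}(T)}=\mathbb E\,\|\xi\|^{-d}\le\sigma_{d,k}.$$

Sum over the simplices to obtain $\kappa_d\le\sigma_{d,k}\operatorname{Vol}(D\cap Q)$. ∎

### 5.2. Evaluation of the constants

*Proof of Lemma 3.4.* For positive numbers $b_1,\dots,b_d$, we have

$$\mathbb E\Bigl(\sum_jb_j\lambda_j\Bigr)^{-d}=\prod_jb_j^{-1}.$$

Both sides equal the ratio of the volumes of the simplices $\{x\ge0:\sum_j b_jx_j\le1\}$ and $\{x\ge0:\sum_j x_j\le1\}$. For $u>0$, the Cauchy–Schwarz inequality gives

$$\Bigl(1+\frac{s_2^2}3+\frac{s_3^2}6\Bigr)^{1/2}\Bigl(1+\frac{u^2}2\Bigr)^{1/2}\ \ge\ 1+\frac{us_2}3+\frac{us_3}6=\lambda_1+\Bigl(1+\frac u3\Bigr)\lambda_2+\Bigl(1+\frac u2\Bigr)\sum_{j\ge3}\lambda_j.$$

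It follows that

$$\sigma_{d,3}\le\frac{(1+u^2/2)^{d/2}}{(1+u/3)\,(1+u/2)^{d-2}}.$$

The choice $u=1$ gives the general bound. For $d=6$, the choice $u=3/4$ gives $0.4707\ldots$

Now let $d=5$. The variable $s_2$ has density $4s^3$, so

$$\sigma_{5,2}=\int_0^14s^3\,(1+s^2/3)^{-5/2}\,ds=24-\tfrac{27}2\sqrt3=0.6173\ldots$$

The triple $(s_2,s_3,s_4)$ has density $24s_4$. Integrating first over $s_4$, we find that

$$\sigma_{5,4}=80\,\bigl[J(1/6)-J(4/15)\bigr],\quad\text{where}\quad J(b):=\int_0^1\!\!\int_0^s\bigl(1+s^2/3+bt^2\bigr)^{-3/2}\,dt\,ds.$$

Use polar coordinates for the point $(s/\sqrt3,\ \sqrt b\,t)$ to obtain

$$J(b)=\sqrt{\frac3b}\int_0^{\arctan\sqrt{3b}}\Bigl[1-\bigl(1+\tfrac13\sec^2\varphi\bigr)^{-1/2}\Bigr]d\varphi=\sqrt{\frac3b}\,\Bigl[\arctan\sqrt{3b}-\arctan\sqrt{\frac{3b}{4/3+b}}\Bigr].$$

In particular,

$$J(1/6)=\sqrt{18}\,\bigl[\arctan\sqrt{1/2}-\pi/6\bigr]=0.389817\ldots,$$

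$$J(4/15)=\tfrac12\sqrt{45}\,\bigl[\arctan\sqrt{4/5}-\arctan\sqrt{1/2}\bigr]=0.383199\ldots$$

Thus $\sigma_{5,4}=0.5294\ldots$ ∎

## 6. Proof of the master inequality

We first prove an estimate around a single center. We then sum over the packing and identify the coefficients by testing on subspaces, as in [MT14, Sec. 8.1]. Throughout, fix $R\ge1$ and set $\tau=\sqrt{R^2-1}$.

### 6.1. Cones are extremal

The next lemma is the main new step. For $R=1$, adding the volume of $K\cap\mathsf B_d$ to both sides gives the claim about the integral (1.2).

**Lemma 6.1 (Local inequality).** *Let $K\subset\mathbb R^d$ be closed and convex, and let $c\in K$. Define*

$$E_c:=\{x:\|x-c\|\le R,\ \operatorname{dist}(x,K)>\tau\},$$

$$U_c:=\{x:\|\Pi_K(x)-c\|<1,\ \operatorname{dist}(x,K)>\tau\}.$$

*Then*

$$\operatorname{Vol}(E_c)\ \le\ R^d\int_{U_c}\bigl(1+\operatorname{dist}^2(x,K)\bigr)^{-(d+2)/2}\,dx.$$

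*Equality holds when $K$ is a cone with apex $c$.*

*Proof.* Assume that $c=0$. We compare the two sides along each ray. Fix a unit vector $\omega$, and write $t(r)=\operatorname{dist}(r\omega,K)$ for $r\ge0$. This function is convex, nonnegative, and 1-Lipschitz, with $t(0)=0$. Hence it is nondecreasing, $t(r)\le r$, and $r\,t'(r)\ge t(r)$ almost everywhere.

Introduce the locally Lipschitz function $G(r):=r^d\,(1+t(r)^2)^{-d/2}$. Almost everywhere,

$$G'(r)=d\,r^{d-1}\,\frac{1+t^2-r\,t\,t'}{(1+t^2)^{(d+2)/2}}\ \le\ \frac{d\,r^{d-1}}{(1+t^2)^{(d+2)/2}}. \tag{6.1}$$

Moreover, (1.3) shows that

$$G(r)<1\quad\Longrightarrow\quad\|\Pi_K(r\omega)\|^2\le r^2-t(r)^2<1. \tag{6.2}$$

Let $r_0=\sup\{r:t(r)\le\tau\}$, so that $t(r)>\tau$ exactly when $r>r_0$. If $r_0\ge R$, the ray misses $E_0$, and there is nothing to prove.

Otherwise, the ray meets $E_0$ in the interval $(r_0,R]$, and $G(r_0)=r_0^d/R^d<1$. Let $r_1$ be the first point beyond $r_0$ where $G=1$, with $r_1=\infty$ if there is none. In the latter case, $G(r)\to1$ as $r\to\infty$ because $1>G(r)\ge r^d(1+r^2)^{-d/2}$.

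By (6.2), the point $r\omega$ belongs to $U_0$ for $r_0<r<r_1$. Integrate (6.1) over this interval to obtain

$$R^d\int_{r_0}^{r_1}\frac{r^{d-1}\,dr}{(1+t^2)^{(d+2)/2}}\ \ge\ \frac{R^d}{d}\Bigl(1-\frac{r_0^d}{R^d}\Bigr)=\int_{r_0}^Rr^{d-1}\,dr.$$

Integration over $\omega$ proves the inequality.

If $K$ is a cone, then $t$ is linear, so (6.1) is an equality. In addition, $\|\Pi_K(r\omega)\|^2=r^2-t(r)^2$, which is a nondecreasing function of $r$. The ray therefore misses $U_0$ when $r_0\ge R$, and it meets $U_0$ in exactly $(r_0,r_1)$ when $r_0<R$. Equality holds on every ray. ∎

### 6.2. Summation over the centers

*Proof of Theorem 3.1.* Define the weight

$$h(t):=\begin{cases}1,&0\le t\le\tau,\\ R^d\,(1+t^2)^{-(d+2)/2},&t>\tau.\end{cases}$$

Apply Lemma 6.1 with $K=P$ at each center $c\in X$. Every point of $X+R\,\mathsf B_d$ lies within distance $\tau$ of $P$ or belongs to one of the sets $E_c$.

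The open unit balls about the centers are disjoint. Hence the sets $U_c$ are disjoint, and they all lie in the region where $\operatorname{dist}(x,P)>\tau$. Therefore

$$\operatorname{Vol}(X+R\,\mathsf B_d)\ \le\ \int_{\mathbb R^d}h(\operatorname{dist}(x,P))\,dx=\sum_{i=0}^dV_i(P)\int_{\mathbb R^{d-i}}h(\|y\|)\,dy.$$

The identity is Fact 2.1.

To evaluate the coefficients, write $x=(z,y)\in\mathbb R^i\times\mathbb R^{d-i}$. The equality case of Lemma 6.1, with $K=\mathbb R^i\times\{0\}$ and $c=0$, gives

$$\kappa_i\int_{\mathbb R^{d-i}}h(\|y\|)\,dy=\operatorname{Vol}\{\|z\|<1,\ \|y\|\le\tau\}+\operatorname{Vol}\{\|z\|^2+\|y\|^2\le R^2,\ \|y\|>\tau\}.$$

Up to a null set, the two sets on the right partition $R\,\mathsf B_d\cap(\mathsf B_i\times\mathbb R^{d-i})$. By (3.1), the coefficient of $V_i(P)$ is $\kappa_{d-i}\,\mu_i(R)$. ∎
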